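\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\sm}{\mathrm{sm}}

\title[Reconstructing $3$-connected planar graphs]{The reconstruction conjecture for large $3$-connected planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{cards} of a graph $G$ are its subgraphs $G-v$, and $G$ is \emph{reconstructible} if they determine it up to isomorphism. Kelly and Ulam conjectured that all finite graphs on three or more vertices are reconstructible. For infinite graphs this fails even for trees of maximum degree three. For finite planar graphs it has been known only in special cases, such as outerplanar graphs and triangulations.

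We prove the conjecture for all sufficiently large $3$-connected planar graphs. We also show that two such graphs of the same order and size are isomorphic as soon as all but a small fraction of the cards of each occur as cards of the other.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{card} of a graph $G$ is a subgraph $G-v$, considered up to isomorphism. Graphs with the same multiset of cards are \emph{hypomorphic}, and $G$ is \emph{reconstructible} if all graphs hypomorphic to it are isomorphic to it.

\begin{conj}[Kelly and Ulam]\label{c:rc}
All finite graphs on three or more vertices are reconstructible.
\end{conj}

The classical survey is by Bondy and Hemminger \cite{BH77}, and \cite{DJKLV26} is a recent one. Finiteness matters even for very sparse graphs. Bowler, Erde, Heinig, Lehner and Pitz \cite{BEHLP17} found non-reconstructible infinite trees of maximum degree three, and later one-ended examples of bounded degree \cite{BEHLP18}. They build the isomorphisms between cards one at a time and enlarge the graphs at every step. It is natural to ask whether such a system of isomorphisms can exist in a large finite sparse graph. Planar graphs have been a test case for Conjecture~\ref{c:rc} since the 1970s.

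\begin{prob}\label{p:planar}
Is every finite planar graph on three or more vertices reconstructible?
\end{prob}

Kelly \cite{K57} settled the case of trees, and Giles \cite{G74} that of outerplanar graphs. Fiorini and Lauri \cite{FL81} and Lauri \cite{L81} reconstructed the maximal planar graphs. Bilinski, Kwon and Yu \cite{BKY07} reconstructed some further special planar graphs, and proved that a graph hypomorphic to a planar graph is planar. More is known about the weaker problem of reconstruction from edge-deleted subgraphs; see the references in \cite{I26b}.

As far as we know, Problem~\ref{p:planar} has remained open for \emph{polyhedral} graphs, that is, for $3$-connected planar graphs. We solve it for all but finitely many of them.

\begin{theorem}\label{t:main}
There is an $n_0$ such that every $3$-connected planar graph with at least $n_0$ vertices is reconstructible.
\end{theorem}

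There is no restriction on the degrees or on the lengths of the faces. To distinguish two polyhedral graphs, our proof needs neither all the cards nor their multiplicities.

\begin{theorem}\label{t:robust}
There are $\varepsilon>0$ and $n_0$ with the following property. Let $G$ and $H$ be polyhedral graphs with $n\ge n_0$ vertices and the same number of edges. Suppose that $G-v$ is a card of $H$ for all but $\varepsilon n$ vertices $v$ of $G$, and that $H-w$ is a card of $G$ for all but $\varepsilon n$ vertices $w$ of $H$. Then $G\cong H$.
\end{theorem}

This is false for general graphs. Ivanov \cite{I26a} has constructed non-isomorphic connected graphs with the same degree sequence that share an arbitrarily large fraction of their cards.

Theorem~\ref{t:robust} implies Theorem~\ref{t:main}. If $H$ is hypomorphic to a large polyhedral graph $G$, then it has as many edges as $G$ \cite{K57}, it is planar \cite{BKY07}, and it is $3$-connected because its cards are $2$-connected.

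The proof is by compactness and gives no value for $n_0$. It leaves Problem~\ref{p:planar} open for small polyhedral graphs and for planar graphs of lower connectivity.

Section~\ref{s:sketch} outlines the argument. Section~\ref{s:card} compares two polyhedral graphs with a common card, and Section~\ref{s:limit} introduces the limit in which we work. Section~\ref{s:visible} contains the main tools, and Section~\ref{s:proof} proves Theorem~\ref{t:robust}. Undefined terms are as in \cite{D}.

\section{Sketch of the proof}\label{s:sketch}

An isomorphism of polyhedral graphs is determined by the image of one flag (an incident vertex, edge and face), and there are fewer than $12n$ flags. Suppose that $G\not\cong H$, but that for almost every vertex $v$ we have an isomorphism $G-v\to H-v'$. We call it the \emph{move} at $v$.

Fix a flag $\rho$ of $G$ and let $\rho'$ be its image under a move. If we explore $G$ from $\rho$ and $H$ from $\rho'$ in parallel, we expect to find a discrepancy near $v$. We show that this happens for a positive fraction of all $v$. The difficulty is that $G-v$ may have $2$-separators, at which the move can reflect part of the drawing.

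A bound on small edge cuts then shows that $\rho'$ determines $v$ up to boundedly many choices. So the moves spread $\rho$ over a positive fraction of the flags of $H$. Counting near-isomorphisms is an old idea in edge reconstruction, see M\"uller \cite{M77}; here we only have to gain a constant factor.

Now take a flag $\rho$ whose surroundings are rare. Its images cannot all look rare, so the moves must alter the graph near $\rho$. We show that they do so by inserting a vertex there. Hence there is one graph $G^+=G+h$ with $G^+-v\cong H$ for many $v$. In $H=G^+-u$, the gap left by $u$ is again rare. The same argument shows that the move of $H$ at $v$ fills this gap, and that it can only do so by restoring $u$. But then $G^+-v$ is isomorphic to both $G$ and $H$.

To make ``near'' and ``rare'' precise, we pass to an ultraproduct with its Loeb measure, as in Elek and Szegedy \cite{ES12}. Its components play the role of the local limits of Benjamini and Schramm \cite{BS01}. The measure is what remains of finiteness, and it has no counterpart in the examples of \cite{BEHLP17}.

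\section{Two completions of one card}\label{s:card}

Polyhedral graphs will have at least five vertices and are drawn on the sphere. The drawing is unique by Whitney's theorem \cite{W32}. We identify faces with their boundary cycles. Two faces are disjoint or meet in a vertex or an edge, and any two vertices of a $3$-separator lie on a common face. The \emph{link} of a vertex $v$ in a polyhedral graph $K$ is the face of $K-v$ in which $v$ lies.

A \emph{flag} of a $2$-connected plane graph consists of a vertex, an edge and a face that are mutually incident. The involutions $r_0,r_1,r_2$ change its vertex, its edge and its face, respectively. They turn the set of flags into a connected cubic graph with three edge colours, the \emph{flag graph}. A pair $\{\alpha,r_1\alpha\}$ is a \emph{corner}.

\begin{defn}[Move]
Let $K$ and $K'$ be polyhedral graphs with the same numbers of vertices and edges. A \emph{move} at $v$ from $K$ to $K'$ is an isomorphism $K-v\to K'-v'$ for some vertex $v'$ of $K'$.
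\end{defn}

Given a move, we identify the two cards and write $F=K-v=K'-v'$. Note that $\deg v=\deg v'$.

\begin{defn}[Lobe]
A \emph{fragment} of $F$ is a non-empty set $P$ of vertices with $|N_F(P)|=2$ and $P\cup N_F(P)\ne V(F)$. A \emph{lobe} is an inclusion-minimal fragment that has at least two vertices. Its two neighbours are its \emph{terminals}.
\end{defn}

Minimal fragments are connected. By $3$-connectivity, every fragment contains a neighbour of $v$ and a neighbour of $v'$.

\begin{lemma}\label{l:lobe}
Let $P$ be a lobe with terminals $x,y$. Then $P$ meets no $2$-separator of $F$, it neither meets nor is adjacent to any other minimal fragment, and $F[P\cup\{x,y\}]+xy$ is $3$-connected.
\end{lemma}

\begin{proof}
Suppose that $\{a,b\}$ separates $F$ and $a\in P$. A component of $F-\{a,b\}$ avoiding $x$ and $y$ would be a fragment inside $P-a$. So there are two components, one containing $x$ and the other $y$. Some $x$--$y$ path avoids $P$, so $b\notin P$. A component of $P-a$ is therefore adjacent to only one of $x,y$, and is a smaller fragment. This proves the first assertion. The second follows, since the neighbourhood of a fragment is a $2$-separator. Finally, a $2$-separator of $F[P\cup\{x,y\}]+xy$ would cut off a fragment properly contained in $P$.
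\end{proof}

The two faces of $F[P\cup\{x,y\}]+xy$ at the edge $xy$ give two internally disjoint $x$--$y$ paths, the \emph{sides} of $P$. In every drawing of $F$ they bound a disc containing exactly the edges that meet $P$. Reflecting this disc gives another drawing, and by Lemma~\ref{l:lobe} different lobes can be reflected independently.

The vertex $v$ lies outside the disc, and its neighbours in $P$ all lie on one side, the \emph{front} of $P$. The other side is the \emph{back}. We call $P$ \emph{turned} if the neighbours of $v'$ in $P$ lie on the back. In that case every neighbour of $v$ in $P$ has smaller degree in $K'$ than in $K$.

\begin{lemma}\label{l:drawings}
The drawing of $F$ in $K'$ arises from its drawing in $K$ by reflecting the turned lobes. If $F$ is not $3$-connected, the drawings can be identified so that $v$ and $v'$ lie in corresponding faces.
\end{lemma}

\begin{proof}
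If $F$ is $3$-connected, this is Whitney's theorem. Otherwise choose a neighbour of $v$ in each minimal fragment. Obtain $F^*$ from $F$ by joining the chosen vertices by an edge if there are two of them, and by joining them to a new vertex if there are more. Every fragment contains a chosen vertex, so $F^*$ is $3$-connected.

The drawing of $F$ in $K$ extends to $F^*$ inside the face of $v$. After reflecting the turned lobes, the drawing of $F$ in $K'$ extends to $F^*$ inside the face of $v'$. Now apply Whitney's theorem to $F^*$.
\end{proof}

We identify the flags of $F$ with the flags of $K$ whose edges avoid $v$. By Lemma~\ref{l:drawings}, each such flag $\alpha$ corresponds to a flag $\alpha'$ of $K'$ with the same vertex and the same edge. The map $\alpha\mapsto\alpha'$ commutes with $r_0$ and $r_2$.

Call $\alpha$ \emph{broken} if the edge of $r_1\alpha$ is incident with $v$, or if $(r_1\alpha)'\ne r_1\alpha'$. A path of flags of $F$ is \emph{unbroken} if it never applies $r_1$ to a broken flag. A broken flag lies in a corner of $F$ into which $v$ or $v'$ sends an edge, or in one of the four corners at which a turned lobe meets the rest of $F$. There are at most $\deg v$ lobes, so
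\begin{equation}\label{e:broken}
\text{at most $12\deg v$ flags are broken.}
\end{equation}

If $v$ and $v'$ lie in corresponding faces, let $T$ be the set of terminals of turned lobes. Otherwise $F$ is $3$-connected, and we let $T=N(v)\cap N(v')$; this set has at most two elements. A \emph{$T$-bridge} is an edge of $F$ with both ends in $T$, or a component of $F-T$ together with its edges to $T$. In both cases, at each vertex outside $T$ at most one corner of $F$ contains broken flags. Hence
\begin{equation}\label{e:bridge}
\text{any two flags on edges of one $T$-bridge are joined by an unbroken path.}
\end{equation}
Each turned lobe is a component of $F-T$.

\section{Passing to the limit}\label{s:limit}

\subsection{The ultraproduct}

Suppose from now on that Theorem~\ref{t:robust} is false. For each $k$ take a counterexample $(G_k,H_k)$ with $\varepsilon=1/k$ and at least $k$ vertices. Let $G$ and $H$ be their ultraproducts along a non-principal ultrafilter. They have the same nonstandard number $n$ of vertices.

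Recall that an \emph{internal} set is an ultraproduct of sets. By \L o\'s's theorem, facts about finite graphs hold for $G$ and $H$ when paths, fragments, drawings and so on are understood to be internal. In particular there is no internal isomorphism $G\to H$. The words \emph{finite}, \emph{infinite} and \emph{countable} keep their ordinary meaning. We use the overspill principle: an internal property of all large finite integers also holds for some infinite integer.

Counting measure divided by $n$ extends to a countably additive measure on vertices and on flags, the Loeb measure \cite{Lo75}; see also \cite{ES12}. Measurable sets can be approximated from inside and outside by internal sets. All sets that we measure arise from internal sets by countable Boolean operations.

Below, $K$ is one of $G,H$ and $K'$ is the other. At almost every vertex of $K$ there is a move to $K'$. We choose one internally and call it \emph{the} move at that vertex.

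A \emph{cell} is a vertex or a face. It is \emph{small} if its degree or length is finite, and \emph{large} otherwise. A large vertex is a \emph{hub}. Almost every vertex is small. Let $K^\sm$ be the subgraph induced by the small vertices. In $K^\sm$ and its subgraphs, connectivity always refers to finite paths.

A \emph{galaxy} is a maximal set of flags at finite distance from one another in the flag graph. Galaxies are countably infinite. A vertex, edge or face \emph{belongs} to a galaxy if one of its flags does, so a small vertex belongs to exactly one galaxy. Since the $r_i$ preserve measure, the union of the galaxies that meet a null set is null.

\subsection{Typical galaxies}

A small vertex $v$ \emph{touches} the large faces on which it lies and the hubs on its small faces. It is a \emph{neck} if it touches at least two large cells. An \emph{arc} through a neck $v$ is a curve that joins two of these cells (for a face, a fixed point inside it), passes through $v$, and otherwise runs inside two faces at $v$. Let $d=d(K)$ be the least integer such that the vertices of degree $d$ in $K$ have positive measure.

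\begin{defn}[Typical galaxy]
A galaxy of $K$ is \emph{typical} if it has the following properties.
\begin{enumerate}[label={\upshape(T\arabic*)}]
\item\label{T1} Each of its flags has a small vertex or a small face, each of its small vertices lies on at most one large face, and each of its small faces contains at most one hub.
\item\label{T2} It has no vertex of degree less than $d$.
\item\label{T3} Every arc through one of its necks $v$ extends to a sequence of arcs with the same ends, through necks $\dots,v_{-1},v_0=v,v_1,\dots$, in which consecutive arcs bound non-overlapping discs with finitely many vertices each.
\end{enumerate}
\end{defn}

If a typical galaxy has a neck, then the discs in \ref{T3} cover it, and the two ends of the arcs are its only large cells. We then call it a \emph{strip} between these cells. They are two hubs, or a hub and a face.

\begin{lemma}\label{l:typical}
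Almost every flag lies in a typical galaxy.
\end{lemma}

\begin{proof}
It suffices to show that each property is violated only at a null set of flags. For \ref{T2} this follows from the choice of $d$. For the other two, note that an internal set of large cells has an infinite lower bound $\omega$ on their sizes. So it has $b=O(n/\omega)$ members, and $b/n$ is infinitesimal.

Take an internal set of violations of \ref{T1}, and let $b$ count the large cells involved. The vertex--face incidence graph is simple and planar, so these cells have $O(b)$ incidences with each other. Joining two of the faces through a common vertex, or two of the hubs through a common face, gives a plane multigraph with edge multiplicities at most two. It also has $O(b)$ edges. Hence the violations form a null set.

For \ref{T3}, it is enough by iteration to find one further arc on each side of a given arc. Suppose that this is impossible for a set of necks of positive measure. Pass to an internal subset of positive measure, with one offending arc for each neck, in which the degrees and the small faces used have bounded size. Thinning it by a constant factor, we make the arcs disjoint except at their ends.

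These $t$ arcs form a loopless plane multigraph on $b$ vertices, where $b/t$ is infinitesimal. By Euler's formula, all but at most $2b$ of its faces are digons. The digons are disjoint, so almost all of them contain only finitely many vertices of $K$. Thus almost all the arcs lie between two such digons, a contradiction.
\end{proof}

The \emph{near part} of the link of a small vertex $v$ consists of the vertices at finite distance along the link from a neighbour of $v$.

\begin{lemma}\label{l:structure}
Let $v$ be a small vertex of a typical galaxy $\cG$, and let $U$ be the set of small vertices of $\cG$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item Every edge of $\cG$ has a small end, no two consecutive neighbours of $v$ are hubs, and $U$ is an infinite component of $K^\sm$.
\item If $v$ is not a neck, then the small vertices in the near part of its link form a connected set, and $U-v$ is connected.
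\item If $v$ is a neck, then $U-v$ has two components, both infinite. We call them the \emph{halves} at $v$.
\item If $v$ is a neck between a hub and a face, then each half contains a finite fragment of $K-v$, and all lobes of $K-v$ are finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \ref{T1}, since consecutive edges at a hub are joined along a small face that has no other hub. The near part of the link is a finite cycle, or a double ray if $v$ lies on a large face. Its hubs are those touched by $v$. Deleting them leaves one segment if $v$ is not a neck, and two if it is. With \ref{T3} this gives (ii) and (iii).

In (iv), let $A$ be the hub. The arcs through $v$ and $v_2$ form a closed curve that meets $K-v$ only in $A$ and $v_2$. It encloses a finite fragment, and the same holds for $v_{-2}$. By Lemma~\ref{l:lobe}, a lobe avoids $A$, $v_2$ and $v_{-2}$. It is connected and contains a neighbour of $v$, so it is finite.
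\end{proof}

In particular, in a typical galaxy and in any galaxy isomorphic to one,
\begin{equation}\label{e:nofinite}
\text{deleting a vertex from $U$ leaves at most two components, all infinite.}
\end{equation}

\subsection{Patterns}

The \emph{pattern} of a flag $\alpha$ is the isomorphism type of its galaxy as an edge-coloured graph rooted at $\alpha$. It tells us whether the vertex and the face of $\alpha$ are small, and if so their sizes. Two flags have the same pattern if and only if their $r$-balls are isomorphic for all finite $r$.

A flag is \emph{frequent} if the flags of $G\sqcup H$ with its pattern have positive measure, and \emph{rare} otherwise. The map $r_i$ sends the flags with the pattern of $\alpha$ bijectively to those with the pattern of $r_i\alpha$. So all patterns in one galaxy have the same measure. Hence we may speak of frequent and rare galaxies, and a frequent galaxy has only finitely many patterns. By Lemma~\ref{l:typical} it is isomorphic to a typical galaxy.

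Given a move, call a flag $\alpha$ of $F$ \emph{good} if $\alpha$ and $\alpha'$ have the same pattern, and \emph{bad} otherwise.

\begin{lemma}\label{l:rigid}
Consider a move at a small vertex, and let $\alpha$ be joined by unbroken paths to infinitely many flags. If $\alpha$ and $\alpha'$ are both frequent, then $\alpha$ is good.
\end{lemma}

\begin{proof}
The two galaxies have finitely many patterns, so for some finite $r$ these are distinguished by their $r$-balls. By \eqref{e:broken}, some finite unbroken path leads from $\alpha$ to a flag $\beta$ at distance more than $r$ from all broken flags. The $r$-balls at $\beta$ and $\beta'$ are isomorphic, so $\beta$ is good. Following the path back shows that $\alpha$ is good.
\end{proof}

\section{Visible moves}\label{s:visible}

\begin{defn}[Visible move]
A move at a small vertex $v$ is \emph{visible} from a flag $\rho$ if an unbroken path, possibly of infinite length, joins $\rho$ to a bad flag in the galaxy of $v$.
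\end{defn}

We show that many moves are visible from any given corner, and that these moves send it to many different places.

\subsection{Every move is visible from somewhere}

\begin{lemma}\label{l:trace}
Consider any move from $K$ to $K'$ at a small vertex $v$ whose galaxy satisfies \ref{T1} and \ref{T3}.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If a lobe $P$ is turned, the move is visible from every flag of $F$ whose edge meets $P$.
\item If no lobe is turned, the move is visible from every flag outside the galaxy of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{l:structure} applies, as its proof did not use \ref{T2}.

(a) By \eqref{e:bridge}, it suffices to find a bad flag in the galaxy of $v$ whose edge meets $P$. A small neighbour of $v$ in $P$ provides one, since its degree changes. So assume that all neighbours of $v$ in $P$ are hubs. They are consecutive on the link, so there is just one, say $z$.

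Let $f_1,f_2$ be the faces at the edge $vz$; they are small. Let $p_i$ be the other neighbour of $z$ on $f_i$, and put $\alpha_i=(z,zp_i,f_i)$. Then $\alpha_1'=r_1\alpha_2'$. Suppose that both flags are good, and let $\theta_i$ be the isomorphism of galaxies with $\theta_i(\alpha_i)=\alpha_i'$. The automorphism $\tau=\theta_2^{-1}\theta_1$ rotates the galaxy of $v$ by one step about $z$. It maps the path $\pi=f_1-z$ from $p_1$ to $v$ onto the path $f_2-z$ from $v$ to $p_2$.

One terminal $x$ of $P$ lies on $\pi-v$, and the other terminal $y$ lies on $\tau\pi-v$. In $K'$, the face of $\alpha_1'$ consists of the front of $P$ and an $x$--$y$ path $\beta$ outside $P$. This face is as long as $f_1$. Therefore $u=\tau^{-1}y$ lies on $\pi$ exactly $|\beta|$ steps after $x$, where $|\beta|\ge1$ is the length of $\beta$. So $\tau^{-1}x,x,u,y$ are distinct and occur in this order on the link of $z$.

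Let $\Psi$ be the face of $K$ that runs along the back of $P$ on the outside. It contains $x$ and $y$ but not $z$. We claim that $u\in\Psi$. If $\Psi$ is small, then $\tau^{-1}\Psi$ is a face through $\tau^{-1}x$ and $u$ on the same side of the link of $z$, and by planarity it equals $\Psi$. If $\Psi$ is large, then $x$ is a neck, so $\Psi$ is the only large face of the galaxy. As $y$ lies on a large face, so does $u$. This proves the claim.

Now $\Psi$ and $f_1$ share $x$ and $u$, so they share the edge $xu$, and $|\beta|=1$. Thus $\beta$ is the edge $xy$, which meets no lobe, and $\Psi$ consists of this edge and the back of $P$. But $u\notin P\cup\{x,y\}$, a contradiction.

(b) Suppose first that $v$ and $v'$ lie in the same face of $F$. Then $T=\emptyset$, so by \eqref{e:bridge} any bad flag in the galaxy of $v$ will do. Assume that there is none. A small neighbour $u$ of $v$ keeps its degree, so it is adjacent to $v'$. Let $\alpha$ be a flag of $F$ at $u$ such that $r_1\alpha$ lies on the edge $uv$. The isomorphism of galaxies that takes $\alpha$ to $\alpha'$ takes $v$ to $v'$. It therefore maps the near part of the link into the link. It fixes one directed edge of the link, so it fixes the whole near part. Hence $N(v)=N(v')$ and $K\cong K'$, a contradiction.

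Now suppose that $v$ and $v'$ lie in different faces. Then $F$ is $3$-connected, and the link of $v$ is a face of $K'$, of length $\ell$ say. All edges of $F$ lie in one $T$-bridge, except perhaps one edge of the link between two neighbours of $v$. Assume that this bridge has no bad flag in the galaxy of $v$.

Then at least two faces at $v$ have a good flag on the link. One of them is small, so $\ell$ is finite and both have length $\ell$. Summing over the faces $f$ at $v$ gives
\[
\ell=\sum_f(|f|-2)\ge 2(\ell-2)+1 .
\]
So the link is a triangle $zp_1p_2$, where we may assume $z\notin T$. Since $z$ loses an edge, it is a hub, and $p_1,p_2$ are small. The isomorphism of galaxies given by the good flag $(z,zp_1,vzp_1)$ takes $v$ to $p_2$. But $v$ has degree three, while $\deg_{K'}p_2=\deg_Kp_2=\deg_Fp_2+1\ge4$.
\end{proof}

\subsection{Reversals}

One kind of move needs separate treatment. It cuts a strip between two hubs and reattaches one part by its other end.

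Let $A,B$ be two vertices of a $3$-separator in a polyhedral graph $L$. Each end block of the connected graph $L-A-B$ contains neighbours of both $A$ and $B$ other than its cut vertex. Three end blocks would give a $K_{3,3}$ minor, so the blocks are arranged in a path. We colour each vertex by its adjacencies to $A$ and $B$, and call a coloured graph whose blocks are arranged in a path a \emph{chain}. Read from one end, a chain is described by a \emph{word}. The letters of this word are the isomorphism types of the coloured blocks, with the cut vertices at which we enter and leave them marked.

A \emph{tail} of $K$ is a component $C$ of $K^\sm$ that is adjacent to exactly two hubs $A,B$, and in which every finite set lies in a finite component of $K-\{A,B,c\}$ for some $c\in C$. A tail occupies one end of the chain $K-A-B$. So at most two tails have the same hubs.

\begin{defn}[Reversal]
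Let $v$ be a neck of a typical strip between hubs $A,B$, and suppose that $\{A,B\}$ separates the two halves at $v$ in $F$. The move at $v$ is a \emph{reversal} if the halves can be named $C^\circ$ and $C$ so that $v'$ has a neighbour in $C^\circ$ but none in $C$, and infinitely many flags on edges meeting $C^\circ$ are good.
\end{defn}

\begin{lemma}\label{l:reversal}
The vertices whose moves are reversals form a null set.
\end{lemma}

\begin{proof}
Consider a reversal. The graph $F-A-B$ has exactly two components, since a third would give a $K_{3,3}$ minor in $K$. Call them $P^\circ\supseteq C^\circ$ and $P\supseteq C$.

Far out along $C^\circ$ no flag is broken. So there is an isomorphism $\theta$ from the galaxy of $v$ to that of $v'$ which fixes $A$, $B$ and all but finitely many vertices of $C^\circ$. As $v'$ has a neighbour in $P$, property \eqref{e:nofinite} shows that the small vertices of its galaxy are $v'$, the set $C^\circ$, and a connected set $W\subseteq P$ disjoint from $C$. Both $v'$ and $\theta(v)$ separate the two ends of this strip, so one of $C^\circ$ and $\theta(C^\circ)$ contains the other. Since $\theta$ moves only finitely many vertices of $C^\circ$, the two sets are equal. Hence $\theta(v)=v'$ and $\theta(C)=W$.

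It follows that $W$ is a tail of $K$. Let $w$ be its word. Then $P$ is a chain, and its word begins with $w$ whether we read it from $C$ or from $W$.

Suppose that one strip contains five such vertices $u_1,\dots,u_5$ whose sets $P_1,\dots,P_5$ point in the same direction. They have the same tail $W$. Their halves $C_i$ differ by finite non-empty sets and all have the word $w$, so $w$ is eventually periodic. We continue $w$ periodically to infinite lengths.

Define the \emph{run} at an end of a chain as the number of vertices covered by the longest initial part of its word that agrees with $w$. Let $s_i$ be the run of $P_i$ at $C_i$; it is infinite by overspill. The shift between the words of $C_i$ and $C_j$ is an eventual period of $w$. So the five runs stop at the same place, which means that $|P_i|-s_i$ does not depend on $i$. In particular the $s_i$ are distinct.

\emph{Case 1: $|P_i|-s_i$ is finite.} Take $v=u_1$. The word of $P$ and its reverse agree in infinitely many initial letters, and so also in infinitely many final letters. Apart from finitely many letters at each end, both are periodic with the eventual period of $w$. So they are equal, and $P$ has a colour-preserving automorphism $\psi$ that exchanges its ends.

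Choose necks $a\in C^\circ$ and $b\in C$ far out. Then $\theta(a)=a$. Also $\theta(b)=\psi(b)$, since both cut off the same number of vertices of $W$. Use the identity beyond $a$ and on $A,B$, use $\theta$ between $a$ and $b$, and use $\psi$ beyond $b$. This is an internal isomorphism $K\to K'$, a contradiction.

\emph{Case 2: $|P_i|-s_i$ is infinite.} For a polyhedral graph $L$, list the infinite runs at both ends of all chains $L-A'-B'$, over all ordered pairs $(A',B')$. Let $K_i\cong K'$ be the graph produced by the move at $u_i$.

Apart from the last one, every vertex covered by an infinite run is small and is joined to neighbours of both $A'$ and $B'$ by finite paths of small vertices. So if $\{A',B'\}\ne\{A,B\}$, then these vertices avoid $u_i$, $u_i'$ and $C_i^\circ\cup C_i\cup W$. The infinite runs at such pairs are therefore the same in $K$ and in $K_i$. Since the $K_i$ are isomorphic, the list of infinite runs of $K_i$ at the pair $\{A,B\}$ does not depend on $i$. It has at most four entries, but it contains $s_1,\dots,s_5$, a contradiction.

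So each galaxy contains at most eight vertices whose moves are reversals. Take an internal set $Z$ of such vertices, and choose a flag at each. For finite $r$, the $r$-balls around these flags have at least $r$ elements each and cover no flag more than eight times. Thus $r|Z|\le 96n$ for all finite $r$, and $Z$ is null.
\end{proof}

\subsection{Many moves are visible from each corner}

\begin{prop}\label{p:many}
For every flag $\rho$ of $K$, the set of vertices whose moves are visible from $\rho$ or from $r_1\rho$ has positive measure.
\end{prop}

\begin{proof}
Call the edges of $\rho$ and $r_1\rho$ the \emph{root edges}, and let $R$ be the set of their three ends. A lobe of $K-v$ is \emph{remote} if it avoids $R$.

We first assign to each pair $(v,P)$, where $P$ is a remote lobe of $K-v$, a neighbour $z(v,P)\in P$ of $v$, so that different pairs receive different vertices. Suppose that $(v_1,P_1)$ and $(v_2,P_2)$ are such pairs and that some vertex of $P_1\cap P_2$ is adjacent to both $v_1$ and $v_2$. By submodularity,
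\[
|N_K(P_1\cap P_2)|+|N_K(P_1\cup P_2)|\le |N_K(P_1)|+|N_K(P_2)|=6 .
\]
The second term on the left is at least three, as $P_1\cup P_2$ avoids $R$. So $P_1\cap P_2$ is a fragment of both $K-v_1$ and $K-v_2$, and minimality gives $P_1=P_2$.

We may therefore treat each set $P$ separately. If $|P|\ge3$, then Menger's theorem matches $N_K(P)$ into $P$. If $|P|=2$, then both its vertices are adjacent to both terminals. In that case only one $v$ is possible, as two would give a $K_{3,3}$ minor. This defines $z$.

Since $z$ is injective, the number of vertices $v$ with
\begin{equation}\label{e:low}
\deg_K z(v,P)\le d\quad\text{for all remote lobes $P$ of $K-v$}
\end{equation}
is at least the number of vertices of degree at most $d$. So these vertices have positive measure. Take such a $v$. Discarding a null set, we assume that $v$ is small, that its galaxy is typical and contains neither $\rho$ nor a small vertex of $R$, and that its move exists and is not a reversal.

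Suppose that the move is visible from neither $\rho$ nor $r_1\rho$. By Lemma~\ref{l:trace}, some lobe is turned and all turned lobes are remote. For each turned lobe $P$, the vertex $z(v,P)$ has degree less than $d$ in $K'$, by \eqref{e:low}. Let $Q$ be a $T$-bridge containing a root edge. It has at least two vertices in $T$. By \eqref{e:bridge}, its flags in the galaxy of $v$ are good. So \ref{T2} implies:
\begin{itemize}
\item[$(*)$] No small vertex of $Q$ in the galaxy of $v$ is joined in $(K')^\sm$ to a vertex $z(v,P)$ with $P$ turned.
\end{itemize}

\emph{Case 1: $v$ is not a neck.} By $(*)$ and Lemma~\ref{l:structure}(ii), $Q$ contains no small vertex of the near part of the link. But $T$ lies on the link. A finite link has at most one hub, so the link must be infinite, and its near part is a double ray without hubs.

The fronts of the turned lobes are edge-disjoint subpaths of the link that meet this double ray. So at most two vertices of $T$ lie outside it. Since $Q$ contains no neighbour of $v$, the set $Q-T$ is not a fragment. Hence $Q$ is the edge between these two vertices. This cannot hold for both root edges.

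\emph{Case 2: $v$ is a neck.} We claim that the terminals $x,y$ of an infinite remote lobe are two hubs of the strip. By Lemma~\ref{l:structure}(iv), if there is such a lobe then the strip has two hubs $A,B$. Suppose that $A\notin\{x,y\}$. All but finitely many necks $v_i$ lie in the component of $F-\{x,y\}$ containing $A$, and so does $B$ unless it is a terminal. Every other component contains a neighbour of $v$, and is therefore confined to finitely many discs of the strip. So the lobe is the component containing $A$, and every vertex outside it is $B$ or a small vertex of the strip. This is impossible for the three vertices of $R$, which proves the claim.

By $(*)$, $Q$ contains no small terminal of a finite turned lobe. So its vertices in $T$ are exactly two hubs $A,B$ of the strip. Choose the root edge to be different from $AB$. Then $P^\circ=Q-\{A,B\}$ is a component of $F-A-B$. There is exactly one other component $P$, and each of the two contains a half at $v$.

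A neighbour of $v$ in $P^\circ$ has good flags, so it is adjacent to $v'$. Every lobe contains a neighbour of $v'$, so by $(*)$ no finite lobe is turned. Hence $P$ itself is a turned lobe. Its back lies on a face containing both $A$ and $B$. By \ref{T1} this face does not belong to the strip, so $v'$ has no neighbour in the half inside $P$. The move is therefore a reversal, a contradiction.
\end{proof}

\subsection{Visible moves have many different images}

We use the bound on \emph{important cuts}, which were introduced by Marx \cite{Ma06}. The constant goes back to Chen, Liu and Lu \cite{CLL09}; see \cite[Section~8.2]{PA15}. We apply it in the manner of the anti-isolation arguments used in parameterized algorithms.

\begin{theorem}[\cite{Ma06,CLL09}]\label{t:cuts}
Let $s,t$ be distinct vertices of a finite graph, and let $c$ be a positive integer. Consider the vertex sets that contain $s$, avoid $t$, and are left by at most $c$ edges. There is a family of at most $4^c$ such sets such that every connected such set is contained in a member of the family.
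\end{theorem}

\begin{prop}\label{p:spread}
Let $\rho$ be a flag of $K$ and $N$ a null set of flags of $K'$. The vertices whose moves are visible from $\rho$ and have $\rho'\in N$ form a null set.
\end{prop}

\begin{proof}
Let $\Gamma$ be the graph on the pairs $(\alpha,\beta)$ of a flag of $K$ and a flag of $K'$, in which $(\alpha,\beta)$ is adjacent to $(r_i\alpha,r_i\beta)$ for $i=0,1,2$. Fix a finite $r$, and let $X$ be the set of pairs whose $r$-balls are not isomorphic.

For the move at $v$, let $Q_v$ consist of the pairs $(\alpha,\alpha')$ such that $\alpha$ is joined to $\rho$ by an unbroken path. Let $V_r$ be the internal set of vertices $v$ of degree at most $r$ for which some $(\alpha,\alpha')\in Q_v\cap X$ has $\alpha$ within distance $r$ of a flag at $v$. Every vertex whose move is visible from $\rho$ lies in some $V_r$. So it suffices to show that the fibres of the map $v\mapsto\rho'$ on $V_r$ have bounded finite size.

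Fix $s=(\rho,\rho')$ and add to $\Gamma$ a vertex $t$ adjacent to all of $X$. For $v$ in this fibre, $Q_v$ is connected and contains $s$. Edges of $\Gamma$ leave it only at broken flags, and it meets $X$ only within distance $r$ of broken flags. By \eqref{e:broken}, it is left by at most $c$ edges in all, where $c$ depends only on $r$.

By Theorem~\ref{t:cuts}, these sets $Q_v$ are covered by $4^c$ sets, each of which has at most $c$ elements in $X$. So every $v$ in the fibre has a flag within distance $r$ of one of $c4^c$ fixed flags.
\end{proof}

\section{The graphs are isomorphic}\label{s:proof}

We now derive a contradiction, which proves Theorem~\ref{t:robust}.

\subsection{Rare flags}

Call a flag of $K$ \emph{popular} if the set of vertices whose moves break it has positive measure. By \eqref{e:broken}, at most $12r/\delta$ flags are broken by the moves at a set of vertices that has measure at least $\delta$ and degrees at most $r$. So there are only countably many popular flags.

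\begin{claim}\label{c:rare}
The set of rare flags of $G\sqcup H$ is non-empty and countable.
\end{claim}

\begin{proof}
By Proposition~\ref{p:many}, the move at some vertex $v$ is visible from a flag outside the galaxy of $v$. So some bad flag $\alpha$ is joined by unbroken paths to infinitely many flags. By Lemma~\ref{l:rigid}, $\alpha$ or $\alpha'$ is rare.

Suppose that the galaxy of a rare flag $\rho$ contains no popular flag. Then almost every move breaks no flag of this galaxy, and so preserves the patterns of $\rho$ and $r_1\rho$. The flags with these two patterns form a null set. This contradicts Propositions~\ref{p:many} and~\ref{p:spread}. So there are only countably many rare galaxies.
\end{proof}

For a flag $\rho$ of $K$, let $C_\rho$ be the component of $K^\sm$ that meets the edge of $\rho$, or the empty set if both ends of this edge are hubs. If $C_\rho$ is a tail, let $D_\rho$ be the union of the tails with the same two hubs. Otherwise let $D_\rho=C_\rho$. The set $D_\rho$ is countable.

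\begin{claim}\label{c:heal}
Let $\rho$ be a rare flag of $K$. For almost every $v$ whose move is visible from $\rho$, the galaxy of $\rho'$ is typical and frequent, and its set of small vertices is $D_\rho\cup\{v'\}$.
\end{claim}

\begin{proof}
By Lemma~\ref{l:typical}, Claim~\ref{c:rare} and Proposition~\ref{p:spread}, we may assume that the galaxy of $v$ and the galaxy $\cG'$ of $\rho'$ are both typical and frequent. By Lemma~\ref{l:reversal}, we may assume that the move is not a reversal. Then $C_\rho$ is non-empty and lies in $\cG'$, and in $K$ it is disjoint from the galaxy of $v$.

We first show that $v'$ belongs to $\cG'$. Suppose not. Then the small vertices of $\cG'$ are exactly those of $C_\rho$. The flags $\rho$ and $\rho'$ have different patterns, so a finite unbroken path joins $\rho$ to a broken flag $\beta$, and $\beta'\in\cG'$. Neither $v$ nor $v'$ sends an edge into its corner. So $\beta'$ lies in a corner at which a turned lobe $P$ meets the rest of $F$, at a terminal $x$ say.

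In $K'$, the two faces at $x$ next to $P$ are a face containing $v'$ and a face $\Psi'$ containing the front of $P$. At least one of these two corners lies in $\cG'$. If the first does, then its face is large, since $v'$ does not belong to $\cG'$. By \ref{T1}, $x$ is then small, so the second corner lies in $\cG'$ too and $\Psi'$ is small. If the first does not, then $x$ is a hub, and again \ref{T1} shows that $\Psi'$ is a small face of $\cG'$. But the front of $P$ contains an edge of the galaxy of $v$. A small end of this edge lies in $C_\rho$, a contradiction.

If $v'$ is not a neck, then by Lemma~\ref{l:structure}(ii) the small vertices of $\cG'$ are those of $C_\rho$ and $v'$. By \eqref{e:nofinite}, $C_\rho$ is not a tail, and we are done.

So let $v'$ be a neck, with halves $C_\rho$ and $C^\circ$. Since $C_\rho$ has no neighbour of $v$, it contains no fragment of $F$. By Lemma~\ref{l:structure}(iv), $\cG'$ is a strip between two hubs $A,B$, and so $C_\rho$ is a tail of $K$. If $C^\circ$ contains no neighbour of $v$, then it is the other tail with these hubs, and we are done.

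Otherwise $C^\circ$ lies in the galaxy of $v$, which is therefore a strip between $A$ and $B$. By \eqref{e:nofinite} and Lemma~\ref{l:structure}, $v$ is a neck with $C^\circ$ as one half. The vertex $v'$ has no neighbour in the other half. As $C_\rho$ is a tail, $A$ and $B$ lie in a $3$-separator of $K$, and hence on a common face. Closing the arc through $v$ inside this face shows that $\{A,B\}$ separates the halves at $v$ in $F$. By Lemma~\ref{l:rigid}, the flags far out along $C^\circ$ are good. So the move is a reversal, a contradiction.
\end{proof}

\subsection{A common supergraph}

By Claim~\ref{c:rare} and symmetry, we may assume that $G$ has a rare flag $\rho$. By Proposition~\ref{p:many}, after replacing $\rho$ with $r_1\rho$ if necessary, the vertices $v$ whose moves are visible from $\rho$ have positive measure. For almost all of them, Claim~\ref{c:heal} shows that each neighbour of $v'$ lies in $D_\rho$ or is a hub adjacent to $D_\rho$.

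This leaves countably many choices for the finite set $N(v')$. So one choice $N$ occurs for all $v$ in a set $S$ of positive measure. Let $G^+$ be $G$ with a new vertex $h$ joined to $N$. Then
\begin{equation}\label{e:super}
G^+-v\cong H\qquad\text{for all }v\in S.
\end{equation}

Choose $u\in S$ whose galaxy is typical and frequent and contains no popular flag and no small vertex of $N$. Let $C$ be the set of small vertices of this galaxy other than $u$. From now on we identify $H$ with $G^+-u$.

\begin{claim}\label{c:gap}
Every flag $\sigma$ of $H$ whose edge meets $C$ is rare and satisfies $C\subseteq D_\sigma$.
\end{claim}

\begin{proof}
A minimal fragment of $G-u$ is connected and contains both a neighbour of $u$ and a vertex of $N$. By the choice of $u$, it is infinite.

Suppose that $u$ is not a neck. Then $C$ is connected, so all the flags $\sigma$ lie in one galaxy of $H$. All lobes are infinite, so Lemma~\ref{l:trace} gives a bad flag $\alpha$ in the galaxy of $u$ that is joined by unbroken paths to infinitely many flags. As $\alpha$ is frequent, Lemma~\ref{l:rigid} shows that $\alpha'$ is rare. Its edge meets $C$, so the claim follows.

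If $u$ is a neck, then by Lemma~\ref{l:structure}(iv) it lies between two hubs. Its halves are two tails of $H$ with the same hubs. By \eqref{e:nofinite}, a galaxy containing a tail is rare.
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Theorem~\ref{t:robust}]
For $v\in S\setminus\{u\}$, consider the move of $H$ at $v$. We claim that for almost all such $v$ it is visible from a flag whose edge meets $C$.

If no lobe is turned, this follows from Lemma~\ref{l:trace}(b). Suppose that a lobe $P$ of $H-v$ is turned. By \eqref{e:super}, adding $u$ to $H-v$ gives a $3$-connected graph, so $P$ contains a neighbour of $u$. Hence some edge of $H-v$ meets both $P$ and $C$, and Lemma~\ref{l:trace}(a) applies.

There are only countably many flags on edges meeting $C$. So for one of them, say $\sigma$, the vertices $v\in S$ whose moves in $H$ are visible from $\sigma$ have positive measure. By Claims~\ref{c:heal} and~\ref{c:gap} and the choice of $u$, we can choose such a $v$, outside the galaxy of $u$ in $G$, with two further properties:
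\begin{itemize}
\item in the graph $K_2=(H-v)+v'\cong G$ produced by the move of $H$ at $v$, the set $C$ lies in a frequent galaxy;
\item the move of $G$ at $v$, which produces $K_1=G^+-v\cong H$, breaks no flag in the galaxy of $u$.
\end{itemize}
By the second property, $u$ has the same galaxy in $K_1$ as in $G$. This galaxy is frequent and satisfies \ref{T1} and \ref{T3}. Moreover,
\[
K_1-u=H-v=K_2-v' ,
\]
so we have a move at $u$ from a copy of $H$ to a copy of $G$.

Each lobe of $H-v$ contains a neighbour of $u$ and a neighbour of $v$, and is therefore infinite. By Lemma~\ref{l:trace}, this last move has a bad flag $\alpha$ in the galaxy of $u$ that is joined by unbroken paths to infinitely many flags. The flag $\alpha$ is frequent. Its edge meets $C$, so $\alpha'$ is frequent by the first property. This contradicts Lemma~\ref{l:rigid}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS01} I.~Benjamini and O.~Schramm, Recurrence of distributional limits of finite planar graphs, \emph{Electron. J. Probab.} 6 (2001), no.~23.

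\bibitem{BKY07} M.~Bilinski, Y.~S. Kwon and X.~Yu, On the reconstruction of planar graphs, \emph{J. Combin. Theory Ser. B} 97 (2007), 745--756.

\bibitem{BH77} J.~A. Bondy and R.~L. Hemminger, Graph reconstruction---a survey, \emph{J. Graph Theory} 1 (1977), 227--268.

\bibitem{BEHLP17} N.~Bowler, J.~Erde, P.~Heinig, F.~Lehner and M.~Pitz, A counterexample to the reconstruction conjecture for locally finite trees, \emph{Bull. Lond. Math. Soc.} 49 (2017), 630--648.

\bibitem{BEHLP18} N.~Bowler, J.~Erde, P.~Heinig, F.~Lehner and M.~Pitz, Non-reconstructible locally finite graphs, \emph{J. Combin. Theory Ser. B} 133 (2018), 122--152.

\bibitem{CLL09} J.~Chen, Y.~Liu and S.~Lu, An improved parameterized algorithm for the minimum node multiway cut problem, \emph{Algorithmica} 55 (2009), 1--13.

\bibitem{PA15} M.~Cygan, F.~V. Fomin, \L.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk and S.~Saurabh, \emph{Parameterized Algorithms}, Springer, 2015.

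\bibitem{D} R.~Diestel, \emph{Graph Theory}, 5th ed., Springer, 2017.

\bibitem{DJKLV26} E.~Dufresne, G.~Jeronimo, J.~Kenkel, H.~Lindo and N.~Villamizar, Shuffling the deck: invariant theory and the graph reconstruction conjecture, arXiv:2604.16567 (2026).

\bibitem{ES12} G.~Elek and B.~Szegedy, A measure-theoretic approach to the theory of dense hypergraphs, \emph{Adv. Math.} 231 (2012), 1731--1772.

\bibitem{FL81} S.~Fiorini and J.~Lauri, The reconstruction of maximal planar graphs. I. Recognition, \emph{J. Combin. Theory Ser. B} 30 (1981), 188--195.

\bibitem{G74} W.~B. Giles, The reconstruction of outerplanar graphs, \emph{J. Combin. Theory Ser. B} 16 (1974), 215--226.

\bibitem{I26a} S.~Ivanov, Nonisomorphic graphs can share an arbitrarily large fraction of their vertex-deleted cards, arXiv:2608.11930 (2026).

\bibitem{I26b} S.~Ivanov, The class edge-reconstruction number of a maximal planar graph is one or two, arXiv:2609.02389 (2026).

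\bibitem{K57} P.~J. Kelly, A congruence theorem for trees, \emph{Pacific J. Math.} 7 (1957), 961--968.

\bibitem{L81} J.~Lauri, The reconstruction of maximal planar graphs. II. Reconstruction, \emph{J. Combin. Theory Ser. B} 30 (1981), 196--214.

\bibitem{Lo75} P.~A. Loeb, Conversion from nonstandard to standard measure spaces and applications in probability theory, \emph{Trans. Amer. Math. Soc.} 211 (1975), 113--122.

\bibitem{Ma06} D.~Marx, Parameterized graph separation problems, \emph{Theoret. Comput. Sci.} 351 (2006), 394--406.

\bibitem{M77} V.~M\"uller, The edge reconstruction hypothesis is true for graphs with more than $n\log_2 n$ edges, \emph{J. Combin. Theory Ser. B} 22 (1977), 281--283.

\bibitem{W32} H.~Whitney, Congruent graphs and the connectivity of graphs, \emph{Amer. J. Math.} 54 (1932), 150--168.

\end{thebibliography}
\end{document}
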